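\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\def\zz{{\bf Z}}
\def\ff{{\bf F}}
\def\qq{{\bf Q}}
\def\cc{{\bf C}}
\def\calc{\mathcal{C}}
\def\calg{\mathcal{G}}
\def\co{\colon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The Concordance Genus of Multiples of a Knot}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{57K10}
\maketitle

The {\it concordance genus} $g_c(K)$ is the smallest Seifert genus $g_3$ that occurs in the concordance class of a knot $K$. It is at least the 4--genus $g_4(K)$. Livingston~\cite{liv1, liv2} computed it for the prime knots of at most ten crossings, the last three cases being $g_c(8_{18}) = g_c(9_{40}) = 3$ and $g_c(10_{82}) = 4$. Kearney settled most knots of eleven crossings~\cite{ke1} and studied the stable concordance genus $\lim g_c(nK)/n$, bounding it below by means of signature jumps~\cite{ke2}.

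For $9_{40}$ and $10_{82}$ those bounds give only $1$ and $2$. The limits were left open in~\cite{liv2}, as was the question of whether the algebraically slice knot $10_{82} \# 9_{42}$ has finite order. Our first result extends the three computations of~\cite{liv2} to the whole subgroup of the concordance group $\calc$ generated by these knots. (Recall that $8_{18}$ has order two.)

\vskip.1in
\noindent{\bf Proposition 1.} {\it Let $K = a\,8_{18}\ \#\ b\,9_{40}\ \#\ c\,10_{82}\ \#\ d\,9_{42}$, with $a \in \{0,1\}$ and $b,c,d \in \zz$. Then $\Delta_K$ divides $\Delta_J$ for every knot $J$ concordant to $K$. Consequently
$$g_c(K) = g_3(K) = 3a + 3|b| + 4|c| + 2|d|.$$}

Thus $9_{40}$ and $10_{82}$, each of stable 4--genus $1$, have stable concordance genus $3$ and $4$, and $g_c(n(10_{82} \# 9_{42})) = 6|n|$.

Our second result concerns all knots. Let $g_a(K)$ be half the least dimension of a rational isometric structure representing the class of $K$ in Levine's algebraic concordance group $\calg$. The inequality $g_c \ge g_a$ is the one used in~\cite{liv2} for $8_{18}$ and $9_{40}$. It gives no growth along the multiples of a knot of finite algebraic order. The following inequality does, unless that order divides two.

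\vskip.1in
\noindent{\bf Proposition 2.} {\it For every knot $K$ and every $n = 2k + \epsilon$ with $k \ge 0$ and $\epsilon \in \{0,1\}$,
$$g_c(nK) \ge k\, g_a(2K) + \epsilon\, g_a(K).$$}

\noindent{\bf Proposition 3.} {\it If $K$ has order four in $\calg$, then $g_c(nK) \ge |n|$ for all $n$. In particular, $K$ has infinite order in $\calc$, and Levine's surjection $\calc \to \calg$ does not split.}
\vskip.1in

That such knots have infinite order was conjectured by Livingston and Naik~\cite[Conjecture 1.4]{ln2}. They proved it when, for some prime $p \equiv 3 \bmod 4$, the $p$--torsion in the homology of the 2--fold branched cover is cyclic of order an odd power of $p$~\cite{ln1, ln2}, and they excluded order four in some further cases~\cite{ln3}.

Several ideas below come from earlier work. The constancy of Casson-Gordon invariants on cosets of an isotropic subgroup was applied to $g_c$ in~\cite{liv1}. The congruence between Casson-Gordon signatures and self-linking numbers is the basis of~\cite{ln1}. Varying the branched cover to avoid finitely many primes is a device of S.-G.~Kim~\cite{kim}, and jumps of twisted signature functions were used to prove independence in~\cite{hkl}. The main new step is Theorem~\ref{splitthm}: a Fourier expansion shows that, after reduction, the summands of a slice connected sum can cancel only in pairs.

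Concordances may be taken to be smooth or topological and locally flat. We write $-K$ for the reversed mirror image of $K$, and $M_K$ for $0$--surgery on $K$.

\section{Algebraic concordance and signature obstructions}

An {\it isometric structure} is a finite dimensional rational vector space $V$ with a nonsingular skew form $B$ and an isometry $T$ having neither $1$ nor $-1$ as an eigenvalue. (Levine~\cite{le} uses a symmetric form $Q$. One passes between the two by $B(x,y) = Q((1+T)^{-1}(1-T)x,y)$.) All subspaces are understood to be $T$--invariant. A {\it metabolizer} is a subspace $P$ with $P = P^\perp$. If $N \subset N^\perp$, then $N^\perp/N$ is Witt equivalent to $V$.

A knot $K$ has the structure $V(K) = H_1(\widetilde M_K;\qq)$, where $\widetilde M_K$ is the infinite cyclic cover, $B$ is Milnor's pairing~\cite{mi1} and $T$ is the deck transformation. Its Witt class is the algebraic concordance class of $K$. Up to Witt equivalence, $V(K)$ is the sum of its primary parts $V_\delta(K)$, where $\delta$ runs over the irreducible symmetric integer polynomials with $\delta(1) = \pm 1$. We have $\dim V_\delta(K) = \deg\delta \cdot \ord_\delta \Delta_K$.

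Let $a_\delta(K)\deg \delta$ be the least dimension of a structure Witt equivalent to $V_\delta(K)$. Then $2g_a(K) = \sum_\delta a_\delta(K) \deg\delta$. Since $2g_3(J) \ge \deg \Delta_J$, Proposition 2 is a consequence of the following theorem.

\begin{theorem}\label{mainthm}
If $J$ is concordant to $nK$, with $n = 2k+\epsilon$ as above, then for every $\delta$,
$$\ord_\delta \Delta_J \ge k\, a_\delta(2K) + \epsilon\, a_\delta(K).$$
\end{theorem}

\begin{proof}[Proof, when $\delta$ has a root on the unit circle]
This case is classical. By~\cite{mi2}, the Witt class of $V_\delta(K)$ is that of an anisotropic hermitian form $h$ over $\qq[t]/(\delta)$, of rank $a_\delta(K)$. It has a signature at each unit root of $\delta$; let $s$ be the largest absolute value of these. Hermitian forms over a number field are classified by rank, determinant and signatures, and one of rank at least three with no definite signature is isotropic~\cite[Chapter 10]{sch}.

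If $s = 0$, then $h$ has even rank and $h \oplus h$ is hyperbolic. So $a_\delta(2K) = 0$ and $a_\delta(J) = \epsilon\, a_\delta(K)$. If $s > 0$, then $h$ is either definite at some root or of rank at most two, and in both cases its rank is $s$. The same reasoning gives $a_\delta(2K) = 2s$ and $a_\delta(J) = ns$. In either case the theorem follows from $\ord_\delta\Delta_J \ge a_\delta(J)$.
\end{proof}

The remaining case occupies the next two sections.

\section{Marked isometric structures}

Fix $\delta$ with no root on the unit circle. In this section $T$ is always annihilated by a power of $\delta$.

\subsection{Reduction to finite linking forms}
Since $\delta$ is symmetric, it has a root outside the unit circle. Hence the resultant of $\delta$ and $t^\ell - 1$ tends to infinity in absolute value with $\ell$. For each large prime $\ell$ choose a prime $p = p(\ell)$ dividing this resultant. The two polynomials have a common root in characteristic $p$. That root is not $1$, because $\delta(1) = \pm1$, so it has order $\ell$. Thus $\ell < p^{\deg\delta}$, and $p(\ell) \to \infty$.

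Given $(V,T)$, let $L$ be the $\zz_{(p)}$--span of a fixed basis of $V$. For large $\ell$ it is invariant under $T^{\pm1}$, and any two given bases yield the same $L$. Put
$$V[\ell] = L/(T^\ell-1)L.$$
This is a finite $p$--group, nontrivial if $V \ne 0$. If $V$ is an isometric structure, then $B$ is unimodular on $L$ for large $\ell$, and
\begin{equation}\label{lkeq}
\lk(x,y) = B((T^\ell-1)^{-1}x,y) \in \qq/\zz_{(p)}
\end{equation}
is a nonsingular symmetric form on $V[\ell]$.

From now on, every statement involving $\ell$ is asserted for all sufficiently large $\ell$. The threshold may depend on the finitely many spaces and maps under discussion.

\begin{lemma}\label{exactlem}
The operation $V \mapsto V[\ell]$ is exact. In particular, it commutes with images, sums and intersections of subspaces, and $U[\ell] = V[\ell]$ implies $U = V$ for a subspace $U$. Moreover, $U^\perp[\ell] = U[\ell]^\perp$.
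\end{lemma}

\begin{proof}
A short exact sequence of spaces gives one of lattices when $p$ is large. As $T^\ell - 1$ is injective, the snake lemma gives exactness. By~\eqref{lkeq}, $U^\perp[\ell]$ annihilates $U[\ell]$. The order of $U[\ell]$ is the $p$--part of the resultant raised to the power $\dim U/\deg\delta$, so these two subgroups have complementary orders.
\end{proof}

\subsection{Markings}
Let $\kappa \in \{2,-2\}$ be a constant; it will be fixed in Lemma~\ref{conglem}.

\begin{definition}
A {\it marking} of an isometric structure $V$ is a sequence of functions $f = f_\ell \co V[\ell] \to \qq$ with
$$f(0) = 0 \qquad\text{and}\qquad f(x) \equiv \kappa \lk(x,x) \mod \zz_{(p)}.$$
Sequences that agree for large $\ell$ are identified.
\end{definition}

Isomorphisms of marked structures are required to preserve markings. A direct sum is marked by the sum of the markings, and $-V$ is obtained by negating both $B$ and $f$.

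Identify $\qq/\zz_{(p)}$ with the $p$--primary part of $\qq/\zz$, and expand
$$f(x) = \sum_{\xi \in V[\ell]} \hat f(\xi)\, e^{2\pi i \lk(\xi,x)}.$$
Let $\supp \hat f$ be the set of {\it nonzero} $\xi$ with $\hat f(\xi) \ne 0$. Since $f(0) = 0$, an orthogonal decomposition $V = \bigoplus U_j$ is a direct sum of marked structures exactly when $\supp \hat f \subset \bigcup U_j[\ell]$.

\begin{lemma}\label{spanlem}
The set $\supp \hat f$ generates $V[\ell]$.
\end{lemma}

\begin{proof}
If $x$ is orthogonal to $\supp\hat f$, then $f(x+y) = f(y)$ for all $y$. Hence $\lk(x,x) + 2\lk(x,y) = 0$ for all $y$. Taking $y = 0$ gives $\lk(x,x) = 0$, and then $x = 0$ because $p$ is odd and $\lk$ is nonsingular.
\end{proof}

\begin{lemma}\label{uniquelem}
A marked structure has exactly one decomposition as a direct sum of indecomposable marked structures.
\end{lemma}

\begin{proof}
Existence follows by induction on dimension. Given two decompositions $\bigoplus U_j$ and $\bigoplus U'_k$, the set $\supp \hat f$ lies in the union of the subgroups $(U_j \cap U_k')[\ell]$. By Lemmas~\ref{exactlem} and~\ref{spanlem}, the mutually orthogonal subspaces $U_j \cap U_k'$ span $V$. They therefore give a marked decomposition refining both of the given ones.
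\end{proof}

\subsection{Cancellation in pairs}

\begin{definition}
A subspace $N \subset N^\perp$ of a marked structure is {\it null} if $f(x+y) = f(y)$ for all $x \in N[\ell]$ and $y \in N^\perp[\ell]$. The structure is {\it reduced} if it has no nonzero null subspace.
\end{definition}

A metabolizer $P$ is null exactly when $f$ vanishes on $P[\ell]$. If $N$ is null, then $N^\perp/N$ inherits a marking. Repeating this operation leads to a reduced structure, which we call a {\it reduction} of $V$.

\begin{lemma}\label{redlem}
If $V \oplus W$ has a null metabolizer and $N \subset V$ is null, then $(N^\perp/N) \oplus W$ has a null metabolizer.
\end{lemma}

\begin{proof}
Let $P$ be the given metabolizer. The image $P'$ of $P \cap (N^\perp \oplus W)$ is a metabolizer of $(N^\perp/N) \oplus W$, by the usual linear algebra. By Lemma~\ref{exactlem}, each element of $P'[\ell]$ lifts to $P[\ell]$, where the marking vanishes.
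\end{proof}

\begin{theorem}\label{splitthm}
Suppose that $V_1, \ldots, V_r$ are reduced and that $V_1 \oplus \cdots \oplus V_r$ has a null metabolizer $P$. Then there are marked decompositions $V_i = \bigoplus_{j \ne i} U_{ij}$ with $U_{ij} \cong -U_{ji}$.
\end{theorem}

\begin{proof}
Let $f_i$ be the marking of $V_i$, and put $N = P \cap V_i$. The orthogonal complement of $N$ in $V_i$ is the projection of $P$ to $V_i$. So each $y \in N^\perp[\ell]$ is the $i$th coordinate of an element of $P[\ell]$. Adding $x \in N[\ell]$ to that element changes no other coordinate, and $\sum f_j$ vanishes on $P[\ell]$. Hence $f_i(x+y) = f_i(y)$. Thus $N$ is null, and since $V_i$ is reduced,
$$P \cap V_i = 0.$$

For $j \ne i$, let $U_{ij}$ be the projection of $P \cap (V_i \oplus V_j)$ to $V_i$. If $i,j,k$ are distinct, an element of $V_i \oplus V_j$ and an element of $V_i \oplus V_k$ pair only through their $i$th coordinates. As $P$ is isotropic, $U_{ij} \perp U_{ik}$.

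Now expand the vanishing of $\sum f_j$ on $P[\ell]$:
$$\sum_j \sum_{\eta \in V_j[\ell]} \hat f_j(\eta)\, e^{2\pi i \lk(\eta, x)} = 0 \qquad \text{for all } x \in P[\ell].$$
Two elements $\eta$, $\eta'$ define the same character of $P[\ell]$ exactly when $\eta - \eta' \in P[\ell]$. Let $\xi \in \supp \hat f_i$. Since $P[\ell] \cap V_i[\ell] = 0$, no other element of $V_i[\ell]$ defines the same character as $\xi$. Distinct characters are linearly independent, so there are $j \ne i$ and $\eta \in V_j[\ell]$ with $\xi - \eta \in P[\ell]$. By Lemma~\ref{exactlem}, $\xi \in U_{ij}[\ell]$. We have shown that
$$\supp \hat f_i \subset \bigcup_{j \ne i} U_{ij}[\ell].$$

By Lemma~\ref{spanlem}, the $U_{ij}$ span $V_i$. They are mutually orthogonal and $B$ is nonsingular, so their sum is direct. The displayed inclusion makes it a marked decomposition. Finally, $P \cap (V_i \oplus V_j)$ meets neither summand, so it is the graph of an isomorphism $U_{ij} \to U_{ji}$. Both the form and the marking vanish on this graph, which means that the isomorphism negates them.
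\end{proof}

\section{Casson-Gordon invariants and the general bound}

\subsection{The marking of a knot}
Let $\Sigma_\ell(K)$ be the $\ell$--fold branched cover of $K$, with $\ell$ prime. To a character $\chi$ of $H_1(\Sigma_\ell(K))$ of prime power order, Casson and Gordon~\cite{cg} assign an invariant $\tau(K,\chi) \in W(\cc(t)) \otimes \qq$. Let $\sigma(K,\chi) \in \qq$ be the limit of its signature as $t \to 1$ along the upper half of the unit circle. This number changes sign under $K \mapsto -K$ and is additive under connected sum~\cite{gi, lit}. For $x \in H_1(\Sigma_\ell(K))$, let $\chi_x$ be the character given by linking with $x$.

\begin{theorem}[Casson-Gordon~\cite{cg}]\label{cgthm}
Let $D$ be a slice disk for $K$, and let $M$ be the kernel of $H_1(\Sigma_\ell(K)) \to H_1(\Sigma_\ell(D))$. Then $M$ is a metabolizer of the linking form, and $\tau(K,\chi_x) = 0$ for every $x \in M$ of prime power order.
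\end{theorem}

The next lemma is in~\cite[Sections 3 and 4]{ln1} for 2--fold covers and characters of prime order. The proof is the same in general.

\begin{lemma}\label{conglem}
There is a universal $\kappa \in \{2,-2\}$ such that $\sigma(K,\chi_x) \equiv \kappa \lk(x,x)$ modulo $\zz$ whenever the order of $x$ is a power of an odd prime.
\end{lemma}

\begin{proof}
Let $\chi_x$ take values in $\zz/d$, with $d$ odd. The number $\sigma$ is defined for any closed 3--manifold over $\zz/d \times \zz$, and it is an integer if the manifold bounds over that group. It therefore gives a homomorphism $\Omega_3(\zz/d \times \zz) \to \qq/\zz$. Projection is an isomorphism $\Omega_3(\zz/d \times \zz) \to \Omega_3(\zz/d)$, and self-linking maps the latter group isomorphically onto $\frac1d\zz/\zz$. On the generator $L(d,1)$ the self-linking number is $\pm 1/d$ and $\sigma \equiv \pm 2/d$, with signs independent of $d$.

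The manifold that defines $\tau(K,\chi_x)$ is obtained from $\Sigma_\ell(K)$ by surgery on the lift of $K$. That curve is null homologous, so the two manifolds are bordant over $\zz/d$.
\end{proof}

Return to the fixed $\delta$ and the primes $p(\ell)$. Let $A(K)$ be the Alexander module, so that $H_1(\Sigma_\ell(K)) = A(K)/(t^\ell-1)A(K)$. For large $p$, the localization $A(K)_{(p)}$ is a lattice in $V(K)$ and is the sum of its intersections with the primary parts. Hence $V_\delta(K)[\ell]$ is an orthogonal summand of $H_1(\Sigma_\ell(K))$.

On this summand the linking form is~\eqref{lkeq}, up to a universal sign that we absorb into $\kappa$. This is the standard formula for a mapping torus. In general it is obtained by averaging the Blanchfield pairing $\pm B(t(t-T)^{-1}x,y)$ over the $\ell$th roots of unity.

By Lemma~\ref{conglem},
$$f(x) = \sigma(K,\chi_x) - \sigma(K,0)$$
is a marking of $V_\delta(K)$. As marked structures, $V_\delta(K \# K') = V_\delta(K) \oplus V_\delta(K')$ and $V_\delta(-K) = -V_\delta(K)$.

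\begin{lemma}\label{slicelem}
If $K$ is slice, then $V_\delta(K)$ has a null metabolizer.
\end{lemma}

\begin{proof}
Let $W$ be the exterior of a slice disk $D$, and let $P_0$ be the kernel of $A(K) \to H_1(\widetilde W)$. By Milnor duality~\cite{mi1}, $P_0 \otimes \qq$ is a metabolizer of $V(K)$. So its $\delta$--primary part $P$ is a metabolizer of $V_\delta(K)$.

For large $p$, the localization $(P_0)_{(p)}$ contains the lattice that defines $P[\ell]$. Since $H_1(\Sigma_\ell(D)) = H_1(\widetilde W)/(t^\ell - 1)$, it follows that $P[\ell]$ lies in the subgroup $M$ of Theorem~\ref{cgthm}. Thus $f$ vanishes on $P[\ell]$.
\end{proof}

\subsection{Proofs of Propositions 2 and 3}

\begin{proof}[Proof, Theorem~\ref{mainthm}, when $\delta$ has no root on the unit circle]
Choose reductions $V$ of $V_\delta(K)$ and $W$ of $V_\delta(J)$. The knot $nK \# {-J}$ is slice. Applying Lemma~\ref{slicelem}, and then Lemma~\ref{redlem} to one summand at a time, we find that $nV \oplus -W$ has a null metabolizer.

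By Theorem~\ref{splitthm} and Lemma~\ref{uniquelem}, the indecomposable summands of $nV \oplus -W$ can be arranged in pairs of the form $\{U,-U\}$. Let $m(U)$ and $m'(U)$ be the multiplicities of an indecomposable $U$ in $V$ and in $W$. Then
$$m'(U) - m'(-U) = n\,\big(m(U) - m(-U)\big),$$
and $m'(U) \equiv n\, m(U) \bmod 2$ if $U \cong -U$.

Let $X$ be the sum of $m(U) - m(-U)$ copies of $U$, over those classes for which this number is positive. Let $Y$ be the sum of one copy of each class with $U \cong -U$ and $m(U)$ odd. The two relations give
$$\dim V_\delta(J) \ge \dim W \ge n \dim X + \epsilon \dim Y = k \dim (2X) + \epsilon \dim (X \oplus Y).$$
Forgetting markings, $X \oplus Y$ is Witt equivalent to $V_\delta(K)$, and $2X$ is Witt equivalent to $V_\delta(2K)$. Dividing by $\deg \delta$ completes the proof.
\end{proof}

\begin{proof}[Proof, Proposition 3]
For some $\delta$ we have $a_\delta(2K) \ne 0$, and so $a_\delta(K) \ge 1$. The number $a_\delta(2K)$ has the parity of $\ord_\delta \Delta_{2K}$, so it is at least $2$. By Theorem~\ref{mainthm}, $\delta^{|n|}$ divides the Alexander polynomial of every knot concordant to $nK$. Hence $g_c(nK) \ge |n|$. Since $\calg$ has elements of order four~\cite{le} and none lifts to an element of finite order, there is no splitting.
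\end{proof}

\begin{example}
{\boldmath {\bf If} $K = 7_7$: $g_c(nK) = 2|n|$.}

The last proof shows that $g_c(nK) = |n|\,g_3(K)$ whenever $\Delta_K$ is irreducible of degree $2g_3(K)$ and $K$ does not have order two in $\calg$. The knot $7_7$ has genus two, algebraic order four, and irreducible polynomial $t^4 - 5t^3 + 9t^2 - 5t + 1$. Its stable concordance genus was left undetermined in~\cite{ke2}.
\end{example}

\section{Twisted polynomials and the 2--fold cover}

Proposition 2 does not detect the repeated factors of $\Delta_{9_{40}}$ and $\Delta_{10_{82}}$ in high multiples. For these we work at a fixed prime. The difficulty is that the homology of a single branched cover does not determine which factors of $\Delta_J$ produce it. We deal with this by using the integral Alexander module and invariants that survive in higher covers.

\subsection{The invariants}
Fix an odd prime $p$, and let $\mu \subset \cc^*$ be the group of roots of unity of $p$--power order. Let $H(K)$ be the $p$--primary part of $H_1(\Sigma_2(K)) = A(K)/(t+1)A(K)$. The linking form identifies $H(K)$ with the group of characters $H(K) \to \mu$.

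Each $\chi \in H(K)$ extends to the 2--fold cyclic cover of $M_K$, taking the value $1$ on the lifted meridian. It thus defines a local system on $\widetilde M_K$ on which $t^2$ acts. Let $E(K,\chi) = H^1(\widetilde M_K; \cc_\chi)$, and let $S$ be the action of $t^2$ on it. This space is finite dimensional, as is recalled in the next proof. Milnor duality gives it a nonsingular $S$--invariant skew-hermitian form (see~\cite{kl, mi1}). All of this is defined over $\qq(\mu)$.

Write $\Delta_{K,\chi}(s)$ for the characteristic polynomial of $S$. The roots of $\Delta_{K,0}$ are the squares of the roots of $\Delta_K$. If $K$ is fibered of genus $g$ and $\chi \ne 0$, then $E(K,\chi)$ is the twisted cohomology of the closed fiber, so $\Delta_{K,\chi}$ has degree $2g-2$.

\begin{definition}
For $\alpha \in \cc^*$, let $m_\alpha(K,\chi)$ be the number of roots of $\Delta_{K,\chi}$ in the coset $\alpha\mu$, counted with multiplicity. If $|\alpha| = 1$, let $\sigma_\alpha(K,\chi)$ be the signature of the form on the sum of the corresponding generalized eigenspaces.
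\end{definition}

Thus $\sigma_\alpha = 0$ if $m_\alpha = 0$, and $\sigma_\alpha = \pm1$ if $m_\alpha = 1$. Replacing $K$ by $-K$ negates $\sigma_\alpha$. The action of $t$ shows that $\sigma_\alpha(K,-\chi) = \sigma_\alpha(K,\chi)$.

\begin{theorem}\label{stablethm}
Let $L = K_1 \# \cdots \# K_r$ be slice. There is a submodule $P \subset A(L)$ such that $P \otimes \qq$ is a metabolizer of $V(L)$, the image $M$ of $P$ in $H(L)$ is a metabolizer, and every $(\chi_i) \in M$ satisfies the following.
\begin{enumerate}
\item $\sum_i \sigma_\alpha(K_i,\chi_i) = 0$ for all $\alpha$ on the unit circle.
\item If $p = 3$ and $\beta = 5 + 2\sqrt6$, then $\sum_i m_\beta(K_i,\chi_i)$ is even.
\end{enumerate}
\end{theorem}

\begin{proof}
Identifying neighborhoods of meridians in the products $M_{K_i} \times I$ gives a cobordism from $\bigsqcup M_{K_i}$ to $M_L$. Let $W$ be its union with the exterior of a slice disk. Let $N$ be $H_1(\widetilde W)$ modulo its $\zz$--torsion, and let $P$ be the kernel of $A(L) \to N$. This is the usual metabolizer of the Blanchfield pairing, and the image of such a metabolizer in $H_1(\Sigma_2(L))$ is a metabolizer of the linking form; see~\cite[Section 2]{fr}.

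Let $\chi \in M$. As a character of $A(L)$ it vanishes on $P$, so it is a character of the submodule $N_0 = A(L)/P$ of $N$. It also vanishes on $IN_0$, where $I = (p^e, t+1) \subset \zz[t^{\pm1}]$ for some $e$. By the Artin-Rees lemma, $I^uN \cap N_0 \subset IN_0$ for some $u$. So $\chi$ defines a character of a subgroup of the finite $p$--group $N/I^uN$, and we extend it to the whole group. The action of $t^2$ on that group is unipotent, so $t^{2p^j}$ acts trivially for large $j$. Hence $\chi$ extends over the $2p^j$--fold cyclic cover of $W$, with value $1$ on the lifted meridians.

The cover $\widetilde W$ has finite dimensional homology over $\ff_p$. Indeed, this holds for the disk exterior and for each $M_{K_i}$, and the pieces of the cobordism are joined along contractible sets in the cover. The cover of $\widetilde W$ determined by $\chi$ has $p$--power degree, so it too has finite dimensional homology over $\ff_p$, and therefore over $\qq$; compare~\cite[Lemma 4]{cg}. Milnor duality applies to it. Passing to $\chi$--eigenspaces, we conclude that the image of $H^1(\widetilde W;\cc_\chi)$ in $\bigoplus E(K_i,\chi_i)$ is its own orthogonal complement. This image is invariant under $S^{p^j}$ and defined over $\qq(\mu)$.

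We may enlarge $j$ so that the eigenvalues of $S$ in $\alpha\mu$ are exactly those with $p^j$th power $\alpha^{p^j}$. The generalized $\alpha^{p^j}$--eigenspace of $S^{p^j}$ is then metabolic, which gives (1).

For (2), the characteristic polynomial of $S^{3^j}$ is, up to a unit, $g(s)\bar g(s^{-1})$ with $g \in \qq(\mu)[s]$. Since $\sqrt6 \notin \qq(\mu)$, the real numbers $\beta^{3^j}$ and $\beta^{-3^j}$ are conjugate over $\qq(\mu)$. They have equal multiplicity in $g$, so $\beta^{3^j}$ has even multiplicity in the product.
\end{proof}

\subsection{A divisibility criterion}

\begin{corollary}\label{divcor}
Let $J$ be concordant to $K = K_1 \# \cdots \# K_r$. There is an isotropic subgroup $M_0 \subset H(K)$ with the following properties.
\begin{enumerate}
\item If $x \in M_0$ and $y \in M_0^\perp$, then each function $\sum_i \sigma_\alpha(K_i, \cdot)$ takes the same value at $x+y$ and at $y$. For $p = 3$ the same is true of $\sum_i m_\beta(K_i,\cdot) \bmod 2$.
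\item If $M_0 = 0$, then $\ord_\delta \Delta_J \ge \ord_\delta \Delta_K$ for every irreducible symmetric $\delta$ such that $p$ divides $\delta(-1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{stablethm} to $K_1 \# \cdots \# K_r \# {-J}$, and put $M_0 = M \cap H(K)$. The projection of $M$ to $H(K)$ is $M_0^\perp$. So for some $z \in H(-J)$, both $(y,z)$ and $(x+y,z)$ lie in $M$. Subtracting the resulting identities gives (1).

If $M_0 = 0$, then $M$ projects onto $H(K)$. Hence the cokernel $C$ of $P \to A(K)$ satisfies $C = (p,t+1)C$. By Nakayama's lemma, $C$ vanishes after localizing at $(p,t+1)$. This ideal contains $\delta$, so $P \otimes \qq$ projects onto $V_\delta(K)$. The $\delta$--primary part of $P \otimes \qq$ has dimension $\frac12(\dim V_\delta(K) + \dim V_\delta(J))$, and (2) follows.
\end{proof}

\section{The knots $8_{18}$, $9_{40}$, $9_{42}$ and $10_{82}$}

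Put $\phi = t^2 - t + 1$, $\psi = t^2 - 3t + 1$ and $q = t^4 - 2t^3 + t^2 - 2t + 1$. Their values at $-1$ are $3$, $5$ and $7$. All four knots are fibered, and we use the following standard data.
$$\begin{array}{c|c|c|c}
K & \Delta_K & H_1(\Sigma_2(K)) & \text{braid}\\ \hline
8_{18} & \phi^2\psi & \zz/3 \oplus \zz/15 & (\sigma_1^{-1}\sigma_2)^4\\
9_{40} & \phi\psi^2 & \zz/5 \oplus \zz/15 & (\sigma_1^{-1}\sigma_3^{-1}\sigma_2)^3\\
10_{82} & \phi^2 q & \zz/63 & \sigma_1^{-4}\sigma_2\sigma_1^{-1}\sigma_2\sigma_1^{-1}\sigma_2^2\\
9_{42} & q & \zz/7 & \text{not needed}
\end{array}$$
We record a symmetric polynomial of degree $2k$ in $s$ by dividing by $s^k$ and writing the result in terms of $v = s + s^{-1}$. The factors $\phi$, $\psi$ and $q$ contribute $v+1$, $v-7$ and $v^2 - 2v - 7$ to $\Delta_{K,0}$.

\subsection{Computing the twisted polynomials}
Characters of order $p$ correspond to nonconstant Fox $p$--colorings, modulo constants. Let $\zeta$ be a primitive $p$th root of unity, let $s = t^2$, and put
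$$R_c = \begin{pmatrix} 0 & \zeta^c \\ \zeta^{-c} & 0 \end{pmatrix}.$$
The representation induced from the character sends a meridian of color $c$ to $tR_c$.

Read an $n$--strand braid from left to right. The letter $\sigma_i$ changes the colors $(c,c')$ in positions $i$ and $i+1$ to $(2c-c',c)$, and $\sigma_i^{-1}$ changes them to $(c',2c'-c)$. The two letters act on vectors $w_1, \ldots, w_{n-1} \in \cc(t)^2$ by
\begin{align*}
\sigma_i &\co (w_{i-1},w_i,w_{i+1}) \mapsto (w_{i-1} + Xw_i,\ -Xw_i,\ w_{i+1} + w_i), & X &= tR_c,\\
\sigma_i^{-1} &\co (w_{i-1},w_i,w_{i+1}) \mapsto (w_{i-1} + w_i,\ -Yw_i,\ w_{i+1} + Yw_i), & Y &= t^{-1}R_{c'},
\end{align*}
with $w_0$ and $w_n$ omitted. (A twisted cocycle makes each meridian act affinely, and $w_i$ is the difference between the fixed points of adjacent meridians.)

The composite $G$ of these maps is the reduced twisted Burau matrix. By~\cite{co}, if the initial colors are $b_1, \ldots, b_n$, then $\det(I-G)$ equals $\det(I - t^nR_{b_1} \cdots R_{b_n})$ times the twisted torsion of the knot exterior, up to a unit. For a fibered knot that torsion is $(1-s)\Delta_{K,\chi}(s)$, the extra factor coming from the boundary of the fiber. Thus
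\begin{equation}\label{buraueq}
\det(I-G) \doteq (1-s)\,\det(I - t^nR_{b_1}\cdots R_{b_n})\,\Delta_{K,\chi}(s).
\end{equation}

\begin{lemma}\label{tablelem}
Write $c_k = \zeta^k + \zeta^{-k}$. Up to Galois conjugacy, the following are all the polynomials $\Delta_{K,\chi}$ with $\chi$ of order $p$, for the listed pairs $(K,p)$.
$$\begin{array}{c|c|c|l}
K & p & \text{initial colors} & \Delta_{K,\chi}\\ \hline
8_{18} & 3 & (0,1,1),\ (0,1,0) & v^2 - 3v - 1\\
9_{40} & 3 & (0,1,1,2) & (v-1)(v-10)\\
10_{82} & 3 & (0,1,0) & (v-2)(v^2 - 2v - 4)\\
9_{40} & 5 & (0,1,1,0) & v^2 - (5-2c_1)v + 15 - c_1\\
9_{40} & 5 & (1,1,4,4) & v^2 - (3-c_1)v - 1 + 2c_1\\
10_{82} & 7 & (0,1,5) & v^3 - (3+c_2)v^2 - (4c_1 - 2c_2 + c_3)v + 6c_1 + c_2
\end{array}$$
\end{lemma}

\begin{proof}
Scaling a coloring conjugates the polynomial, so it is enough to treat one coloring from each line. There is only one line except in two cases.

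For $8_{18}$ and $p = 3$, the period of the braid arranges the four lines in two orbits. These are represented by the listed colorings and are exchanged by an orientation reversing symmetry. For $9_{40}$ and $p = 5$, the colorings modulo constants are $(x_0,\ x_1,\ 2x_0 - x_2,\ -x_0)$ with $x_0 + x_1 + x_2 = 0$. One period of the braid permutes the $x_i$ cyclically, so the six lines form two orbits, those of $(0,1,-1)$ and $(1,1,-2)$.

The entries now come from expanding the $4 \times 4$ and $6 \times 6$ determinants in~\eqref{buraueq}. The middle factor on the right is $1-s^3$ for the 3--braids. For $9_{40}$ it is $1 + s^2 + s^4$ when $p = 3$ and $(1-s^2)^2$ when $p = 5$. If $\Delta_{K,\chi}$ is normalized to have constant term $1$, the unit is $s^{-k}$, where $k$ is the number of negative letters in the braid.
\end{proof}

As a check, each entry multiplied by $v-2$ is congruent to $\Delta_{K,0}$ modulo $1 - \zeta$. One can also evaluate in finite fields. With $t = 2$ and $\zeta = 3$ in $\ff_{11}$, both sides of~\eqref{buraueq} equal $5$ for the fourth row and $1$ for the fifth. With $t = 2$ and $\zeta = 7$ in $\ff_{29}$, both sides equal $6$ for the last row.

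\subsection{Proof of Proposition 1}
Write $K$ as the sum of its prime factors $K_i$. By Corollary~\ref{divcor}(2), it suffices to show that $M_0 = 0$ for $p = 3$, $5$ and $7$. The genus formula then follows, since $\deg\Delta_K = 2g_3(K)$.

Taking $y = 0$ in Corollary~\ref{divcor}(1), every $x = (x_i) \in M_0$ satisfies
\begin{equation}\label{sigeq}
\sum_{x_i \ne 0} \big(\sigma_\alpha(K_i,x_i) - \sigma_\alpha(K_i,0)\big) = 0 \qquad \text{for all } |\alpha| = 1.
\end{equation}
Note that all copies of a given knot occur in $K$ with the same sign. Let $\theta$ be a unit complex number with $\theta + \theta^{-1} = 1 - 2\sqrt2$. It is a simple root of the untwisted polynomials of $10_{82}$ and $9_{42}$.

\vskip.1in
\noindent{\bf The prime $3$.} The noncyclotomic factors that occur are
$$v^2 - 3v - 1, \quad v^2 - 2v - 4, \quad v^2 - 2v - 7, \quad v - 7, \quad v - 10.$$
Their largest roots are distinct and exceed $2$. The maximum modulus of the conjugates of an algebraic number is unchanged on multiplying by a root of unity. So roots $s$ of different factors lie in different cosets of $\mu$. Each quadratic factor has just two roots $s$ on the unit circle. These are inverse to each other and are not roots of unity, so they too lie in different cosets.

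Let $x \in M_0$ have order three. Take $\alpha$ to be a unit root of the first factor. The left side of~\eqref{sigeq} is $\pm1$ if $x$ has a nonzero component in $H(8_{18})$, so it has none. Next take $\alpha = \theta$. Up to sign, the left side counts the copies of $10_{82}$ on which $x$ is nonzero, so there are none. An element of $M_0$ of order nine would have a nonzero multiple of order three in $H(c\,10_{82})$, which we have just excluded. Hence
$$M_0 \subset H(b\,9_{40}) = \ff_3^{|b|}.$$

The linking form on this group is a multiple of the dot product. So $M_0$, being isotropic, contains no vector with exactly one or two nonzero coordinates. Let $C$ be its orthogonal complement in $\ff_3^{|b|}$.

The number $\beta = 5 + 2\sqrt6$ corresponds to $v = 10$. Thus $m_\beta(9_{40},\chi)$ is $1$ for $\chi \ne 0$ and $0$ for $\chi = 0$. By Corollary~\ref{divcor}(1), the parity of the number of nonzero coordinates of $y \in C$ is unchanged by adding elements of $M_0$. If $\omega \in \ff_4$ has order three, this parity equals
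$$\sum_i (\omega^{y_i} + \omega^{-y_i}) \in \ff_4.$$
The $2|b|$ characters $y \mapsto \omega^{\pm y_i}$ of $C$ are distinct, since a coincidence would give a vector of $M_0$ with one or two nonzero coordinates. They are therefore linearly independent over $\ff_4$, and each must be invariant under translation by $M_0$. Hence $M_0 = 0$.

\vskip.1in
\noindent{\bf The prime $5$.} Take $\alpha = e^{2\pi i/3}$. Then $\sigma_\alpha(9_{40},0) = \pm1$. We claim that $m_\alpha(9_{40},\chi) = 0$ for $\chi \ne 0$.

At $v = -1$ the two quadratics in the table take the nonzero values $21 - 3c_1$ and $3 + c_1$. Any other element of $\alpha\mu$ gives a value of $v$ outside $\qq(c_1)$, all of whose conjugates lie in $[-2,2]$. If it were a root of one of the quadratics, all roots of that quadratic and of its Galois conjugate would lie in $[-2,2]$. But for $c_1 = -(1+\sqrt5)/2$ the sum of the roots exceeds $4$ in both cases. This proves the claim.

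Since $8_{18} = -8_{18}$, we have $\sigma_\alpha(8_{18},0) = 0$, and the sum of $\sigma_\alpha(8_{18},\chi)$ over the four nonzero characters is zero. Let $x \in M_0$, and add the equations~\eqref{sigeq} for $x$, $2x$, $3x$ and $4x$. Up to sign, the result is four times the number of copies of $9_{40}$ on which $x$ is nonzero. So $x$ lies in $H(a\,8_{18})$. That group has order at most five and $x$ is isotropic, so $x = 0$.

\vskip.1in
\noindent{\bf The prime $7$.} The three conjugates of the last polynomial in the table are approximately
\begin{align*}
P_1 &= v^3 - 2.555v^2 - 4.076v + 7.037,\\
P_2 &= v^3 - 1.198v^2 - 3.071v - 4.472,\\
P_3 &= v^3 - 4.247v^2 + 10.147v - 9.565.
\end{align*}
The first two are negative at both $2$ and $-2$, so each has an even number of roots in $[-2,2]$. The third is increasing, and its only real root lies in $(-2,2)$.

Reduce modulo the prime over $13$ at which $(c_1,c_2,c_3) \equiv (7,8,10)$. The cubic becomes $v^3 + 2v^2 + 4v + 11$, which has no root in $\ff_{13}$. So the $P_k$ are irreducible over $\qq(c_1)$. Having nonreal roots, $P_3$ has Galois group $S_3$ over that field. Hence it and its conjugates remain irreducible over the abelian extension $\qq(\mu)$.

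For $z$ on the unit circle, let $r(z)$ be the proportion of its conjugates over $\qq(\mu)$ that lie on the unit circle. This depends only on the coset $z\mu$. Its values are as follows.
\begin{itemize}
\item It is $1/3$ for the unit roots arising from $P_3$, and $2/3$ for any arising from $P_1$ or $P_2$.
\item It is $1/2$ for $\theta^{\pm1}$, because $\sqrt2 \notin \qq(\mu)$.
\item It is $1$ for roots of unity.
\item It is $1$ for any unit root of $\Delta_{9_{42},\chi}$ with $\chi \ne 0$. That polynomial is quadratic over $\qq(\mu)$ and its roots are permuted by $z \mapsto 1/\bar z$, so if one root is on the circle then both are.
\end{itemize}

Let $\alpha$ be a unit root arising from $P_3$. It is not a root of unity, so $\alpha^{-1} \notin \alpha\mu$. By the list, for $10_{82}$ and $9_{42}$ we have $m_\alpha = 0$ for every character except the two characters $\pm\chi$ of $10_{82}$ with polynomial $P_3$. For those two, $m_\alpha = 1$, and their signatures agree.

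If $x \in M_0$ were nonzero on some copy of $10_{82}$, a multiple of $x$ would have component $\chi$ there, contradicting~\eqref{sigeq}. So $x$ is supported on the copies of $9_{42}$. Finally, $\sigma_\theta(9_{42},0) = \pm1$, while the list shows that $\sigma_\theta(9_{42},\chi) = 0$ for $\chi \ne 0$. Equation~\eqref{sigeq} with $\alpha = \theta$ now gives $x = 0$. This completes the proof of Proposition 1. \qed

\section{Problems}

\subsection{Algebraic order two}
When $K$ has order two in $\calg$, Proposition 2 gives no growth. No bound depending only on that order can do so, because of amphicheiral knots. The proof does give linear growth whenever, for some $\delta$, a reduction of the marked structure $V_\delta(K)$ is not isomorphic to its negative. Which Seifert forms force this? Of the four knots left open in~\cite{ke2}, we have not determined the stable concordance genus of $8_1$, $8_{13}$ or $8_{21}$.

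\subsection{Torsion}
By Proposition 3, if $K$ has finite order in $\calc$ then $2K$ is algebraically slice. This does not exclude torsion of order greater than two in $\calc$. Can a knot of order four map to a class of order one or two in $\calg$?

\subsection{The stable 4--genus}
Theorem~\ref{splitthm} uses the exact vanishing of Casson-Gordon invariants, whereas a surface of positive genus only bounds them. Does every knot of algebraic order four have positive stable 4--genus?

\end{document}
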